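\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{THEOREM}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\kk}{\mathbf k}
\newcommand{\Pin}[1]{{\mathbb P}^{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fr}{Fr}
\title[The equality case in Fujita's conjecture]{On polarized $n$-folds whose adjoint bundle $K+nL$ is not spanned}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The equality case of Fujita's freeness conjecture is determined in every dimension. For $L$ ample on a complex projective $n$-fold, a point is a base point of $|K+nL|$ exactly when it is the zero scheme of a section of $F\otimes L$, with $F$ numerically flat of rank $n$ and trivial determinant. The simply connected pairs with a base point are projective space and the pairs with $L^n=1$ and $h^0(L)=n$. Both statements come from a Reider-type theorem in which the extremal degree is allowed. The vector bundle is constructed by reduction modulo $p$.
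\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, with canonical bundle $K$, and let $L$ be an ample line bundle on it. Fujita \cite{Fu87} conjectured that $|K+(n+1)L|$ is free. This was proved for $n\le5$ in \cite{Re,EL,Kaw,YZ}. Han \cite{Han} recently found a linear bound for all $n$, and a proof of the conjecture is given in the preprint \cite{OAI}. The bound cannot be lowered, even for manifolds of general type \cite{Cat}. Manifolds on which $n$ ample summands do not suffice are called {\it Fujita extreme} in \cite{CKMS}. To our knowledge no description of them was available for $n\ge3$.

A stronger, numerical form of the conjecture says that $|K+M|$ is free if $M$ is ample, $M^n>n^n$ and $M^dZ\ge n^d$ for all subvarieties $Z$ of dimension $d$. It is known for $n\le3$, see \cite{Re,Hel,Kaw}. In degree $M^n=n^n$ base points do occur, and vanishing theorems do not say why. Besana and Di Rocco \cite{BD} studied this degree on surfaces, for $M$ spanned, and constructed two families of examples.

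One source of base points is known in all dimensions. By Griffiths and Harris \cite{GH}, if a section of a rank $n$ bundle $E$ vanishes at a single reduced point, that point lies in $Bs|K+\det E|$; see also \cite{Tan}. On a surface Serre's construction gives the converse, and Reider's method rests on it. That construction requires codimension two. In this paper the converse is proved for every $n$ in the range $M^n\ge n^n$, and the bundle is shown to be numerically projectively flat (see section \ref{notation} for definitions).

Theorem \ref{above} shows that a base point forces $M^n=n^n$ and maximal Seshadri constant. Its proof refines the method of \cite{OAI}, although no result of that preprint is assumed. Examples are collected in section \ref{examples}. The main new step is Theorem \ref{sheaf}, where the bundle is recovered in characteristic $p$ from the sections vanishing on a Frobenius neighborhood of the point. Together these results give the following.

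\begin{theo}\label{main}
Let $M$ be an ample line bundle on a smooth complex projective $n$-fold $X$. Let $x\in X$ and assume that $M^dZ\ge n^d$ for every irreducible subvariety $Z\ni x$ of dimension $d$, $1\le d\le n$. The following are equivalent:
\begin{itemize}
\item[i)] $x$ is a base point of $|K+M|$;
\item[ii)] the reduced point $x$ is the zero scheme of a section $s$ of a numerically projectively flat bundle $E$ of rank $n$ with $\det E=M$.
\end{itemize}
When they hold, $M^n=n^n$ and $(E,s)$ is unique up to isomorphism.
\end{theo}

\begin{theo}\label{fujita}
Let $L=L_1,L_2,\dots,L_n$ be ample line bundles on $X$. Then $|K+L_1+\dots+L_n|$ is free unless $L_1\equiv\dots\equiv L_n$ and $L^n=1$. In that case its base points are exactly the finite zero schemes of sections of the bundles $F\otimes L$, with $F$ numerically flat of rank $n$ and $\det F=\sum(L_i-L)$.

If $X$ is simply connected, or more generally if $\pi_1(X)$ has no nontrivial representation in $U(n)$, the system fails to be free if and only if $L_1=\dots=L_n$ and one of the following holds:
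\begin{itemize}
\item[i)] $(X,L)=(\Pin n,\cO(1))$;
\item[ii)] $L^n=1$ and $h^0(L)=n$. The base locus is then the point $Bs|L|$.
\end{itemize}
\end{theo}

For $n=2$ these statements can be extracted from Reider's argument, and no novelty is claimed in that case. The very ampleness part of Fujita's conjecture is not addressed.

\section{Notation}\label{notation}

Additive notation is used for line bundles and $\equiv$ is numerical equivalence. We refer to \cite{Laz} for multiplier ideals, volumes and $\mathbb Q$-twisted bundles. The following notation is used:\\
$\m$, the ideal of $x$, and $\pi$, the blow up of $x$, with exceptional divisor $\mathcal E$;\\
$\varepsilon(L,x)$, the Seshadri constant;\\
$|\alpha|=\sum|\alpha_i|$, for a vector $\alpha$;\\
$\Delta(\cF)=c_1^2-2e\,\mathrm{ch}_2$, the discriminant of a sheaf $\cF$ of rank $e$;\\
$\Val_y$, the set of quasi-monomial valuations, the trivial one included, whose center is a subvariety of $X$ containing the point $y$;\\
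$A(v)$, the log discrepancy of a valuation $v$, see \cite{JM}.

A bundle $E$ of rank $e$ is {\it numerically projectively flat} if $E\langle-c_1(E)/e\rangle$ is nef, and {\it numerically flat} if moreover $c_1(E)\equiv0$. Both properties pass to duals, tensor products and exterior powers.

In sections \ref{larger} and \ref{equal}, $X,M,x$ are as in Theorem \ref{main}, $n\ge2$, and $L$ is the $\mathbb Q$-divisor $M/n$. Thus
\begin{equation}\label{hyp}
L^dZ\ge1\quad\text{for every $Z\ni x$ of dimension $d\ge1$.}
\end{equation}
We fix a very ample multiple $H=rL$ of $M$ such that $T_X(H)$ is spanned and $H^i(X,jH)=0$ for $i,j>0$. We put $R_j=H^0(X,jH)$ and
$$N_j=\dim R_j=L^n(rj)^n/n!+O(j^{n-1}).$$

\section{The basic tools}

Four known results are recalled first. The first builds on work of Demailly--Peternell--Schneider, Simpson and Bando--Siu.

\begin{lemma}\cite[Theorem IV.4.1]{Nak}\label{nak}
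For a reflexive sheaf $E$ on $X$ and an ample divisor $H$ the following are equivalent:
\begin{itemize}
\item[a)] $E$ is a numerically projectively flat bundle;
\item[b)] $E$ is slope semistable for $H$ and $\Delta(E)H^{n-2}=0$;
\item[c)] $E$ is a successive extension of projectively flat Hermitian bundles, all with the same numerical class $c_1/\mathrm{rank}$.
\end{itemize}
\end{lemma}

In particular $c_n(E)=(c_1(E)/n)^n$ for such a bundle of rank $n$.

\begin{lemma}\cite[Theorem 2.3]{KF}\label{kf}
Let $L$ be an ample $\mathbb Q$-divisor, $n\ge2$. Then $\vol(\pi^*L-t\mathcal E)\ge L^n-t^n$ for $t\ge0$. If equality holds on $[0,t_0]$, then $\varepsilon(L,x)\ge t_0$.
\end{lemma}

\begin{lemma}\cite[Theorem 4.4 and Addendum]{Lan}\label{langer}
Consider a smooth polarized projective family over a finitely generated ring. The slope semistable reflexive sheaves on its geometric fibers, whose Hilbert polynomial has its first two coefficients fixed and the third bounded below, form a bounded family.
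\end{lemma}

\begin{lemma}\cite[\S5]{Katz}, \cite[\S2]{DI}\label{cartier}
Let $Y$ be smooth over an algebraically closed field $\kk$ of characteristic $p$, with absolute Frobenius $\Fr$. Let $(\cG,\nabla)$ be a coherent sheaf with an integrable connection. In \'etale coordinates $z_i$ put $\psi_i=(\nabla_{\partial/\partial z_i})^p$.
\begin{itemize}
\item[a)] The $\psi_i$ are horizontal endomorphisms, and the $p$-curvature $\psi=\sum\psi_i\otimes\Fr^*dz_i$ is globally defined. The functor $\Fr^*$ is an equivalence between coherent sheaves and connections with $\psi=0$.
\item[b)] Let $Y$ lift to $W_2(\kk)$. Liftings of Frobenius on an affine cover $\{U_\alpha\}$ give maps $\zeta_\alpha:\Fr^*\Omega^1\to\Omega^1$ on $U_\alpha$ and a cocycle $h_{\alpha\beta}:\Fr^*\Omega^1\to\cO$, with
$d\,h_{\alpha\beta}(\Fr^*dz)=(\zeta_\beta-\zeta_\alpha)(\Fr^*dz)$ for all functions $z$. For the lifting $z_i\mapsto z_i^p$ one has $\zeta(\Fr^*dz_i)=z_i^{p-1}dz_i$.
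\end{itemize}
\end{lemma}

The Koszul argument of \cite{GH} will be needed in the following form.

\begin{prop}\label{koszul}
Let $E$ be numerically projectively flat of rank $n\ge2$, with $\det E$ ample. Let $s$ be a section whose zero scheme is the reduced point $x$.
\begin{itemize}
\item[a)] If $M\equiv\det E$, then $x\in Bs|K+M|$ if and only if $M=\det E$.
\item[b)] Any other such pair $(E',s')$ for $x$, with $\det E'=\det E$, is isomorphic to $(E,s)$.
\end{itemize}
\end{prop}
\begin{proof}
If $W$ is numerically projectively flat with ample determinant, then $H^i(K\otimes W)=0$ for $i>0$, by Lemma \ref{nak} c) and Nakano's vanishing theorem. Consider the resolution
$$0\to\wedge^nE^*\to\dots\to E^*\to\m\to0.$$
After twisting by $K+M$, the terms $\wedge^jE^*$ with $j<n$ have no higher cohomology. Hence $H^1(\m(K+M))=H^n(K+M-\det E)$, which is nonzero exactly when $M=\det E$. Since $H^1(K+M)=0$, this gives a).

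By duality $H^i(E'\otimes\wedge^jE^*)=0$ for $j\ge2$ and $i<n$. So $H^0(E'\otimes E^*)\to H^0(E'\otimes\m)$ is bijective, and a unique map $E\to E'$ sends $s$ to $s'$. By symmetry and uniqueness it is an isomorphism.
\end{proof}

\section{Polarized manifolds of degree larger than $n^n$}\label{larger}

The functional $\Psi$ below, Lemma \ref{closed} a), and the use of a tangential variation and of the Brunn--Minkowski inequality in Lemma \ref{center} come from \cite{OAI}. They lead to a divisor in the class $(n+1)L$. What is added here is that more than one copy of $L$ can be removed from this divisor without changing it near $x$. Put
$$S=\frac1{L^n}\int_0^\infty\vol(\pi^*L-t\mathcal E)\,dt.$$

Fix a large integer $k$. Constants in this section depend neither on $k$ nor on the valuation. A basis $\{s_i\}$ of $R_j$ is {\it adapted} to $v$ if each subspace $\{v\ge\lambda\}$ is spanned by a part of it. With such a basis set
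$$P_j(v)=\sum_ie^{-v(s_i)/rk},\qquad\phi_j(v)=P_j(v)/N_j.$$
Any other basis gives a sum at least as large. Define
$$\Psi(v)=\log\phi_k(v)+\frac{A(v)}{n+1},\qquad\theta(v)=\frac1{kP_k(v)}\sum_{j=0}^{k-1}P_j(v).$$
For $\lambda\in\mathbb R_{\ge0}^{N_k}$ and $a\ge0$, let $X(\lambda,a)$ be the set of points $y$ for which some basis $\{s_i\}$ of $R_k$ and some $v\in\Val_y$ satisfy
\begin{equation}\label{real}
v(s_i)\ge\lambda_i\ \text{ for all }i,\qquad A(v)\le a.
\end{equation}
Part b) of the next lemma is a variant of an argument in \cite{XZ}.

\begin{lemma}\label{closed}\mbox{}
\begin{itemize}
\item[a)] $X(\lambda,a)$ is Zariski closed, and $\{(\lambda,a):x\in X(\lambda,a)\}$ is closed.
\item[b)] Given a basis $\{s_i\}$ of $R_k$ and $u,v\in\Val_x$, there is $w\in\Val_x$ with $w(s_i)\ge u(s_i)+v(s_i)$ for all $i$ and $A(w)\le A(u)+A(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
Call a rational pair $(\lambda',a')$ an {\it approximation} of $(\lambda,a)$ if $a'>a$ and $0\le\lambda'_i\le\lambda_i$, with $\lambda_i'<\lambda_i$ whenever $\lambda_i>0$. Fix a basis and a point $y$. If \eqref{real} can be solved for all approximations, then it can be solved for $(\lambda,a)$. Indeed, retraction to a log resolution of $\sum\dv(s_i)$ keeps the $v(s_i)$, does not increase $A$ and does not shrink the center. The monomial valuations on this resolution which lie in $\Val_y$ and have $A\le a+1$ form a compact set.

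a) We may assume that $\lambda$ and its approximations are nonincreasing. Then \eqref{real} depends only on the flag $\langle s_1,\dots,s_i\rangle$, and its solvability defines a subset $W(\lambda,a)$ of $\mathrm{Flag}(R_k)\times X$. Let $\mathfrak b_i$ be the base ideals of the flag and let $m$ be sufficiently divisible. Then $W(\lambda',a')$ is given by
$$\lct_y\Big(\sum_{\lambda_i'>0}\mathfrak b_i^{m/\lambda_i'}\Big)\le a'/m.$$
It is closed, by semicontinuity of thresholds \cite{DK}. These sets form a directed family with intersection $W(\lambda,a)$. By noetherianity $W(\lambda,a)=W(\lambda',a')$ for a single approximation. As the flag variety is projective, both assertions follow.

b) Put $\lambda_i=u(s_i)+v(s_i)$ and $a=A(u)+A(v)$. For an approximation let $\mathfrak c$ be the ideal generated by the $s_i^{m/\lambda_i'}$ with $\lambda_i'>0$. Let $c<\lct_x(\mathfrak c)$. The summation formula \cite{Tak,JoM} states that
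$$\mathcal J\big((\textstyle\sum\mathfrak a_i)^c\big)=\sum_{\sum c_i=c}\mathcal J\big(\prod\mathfrak a_i^{c_i}\big).$$
So there are $c_i\ge0$ with sum $c$ such that $B=\sum(mc_i/\lambda_i')\dv(s_i)$ is klt at $x$. Then $a\ge u(B)+v(B)\ge mc$. Hence $\lct_x(\mathfrak c)\le a/m$, and \eqref{real} can be solved for every approximation.
\end{proof}

\begin{lemma}\label{minimum}
Assume $S>n/(n+1)$. There is $\eta>0$ such that, for all large $k$, $\Psi$ attains its minimum on $\Val_x$ at a nontrivial valuation $v$, and $\theta(v)\ge\frac1{n+1}+\eta$.
\end{lemma}
\begin{proof}
For a basis of $R_k$ adapted to $\ord_x$, the numbers $\ord_x(s_i)/rk$ are uniformly bounded and their mean tends to $S$. Since $A(\ord_x)=n$, expansion in $t$ gives $\Psi(t\ord_x)\le-c$ for fixed small $t,c>0$ and all large $k$.

For $v\in\Val_x$ and $0\ne s\in R_j$ one has $v(s)\le A(v)\ord_x(s)\le A(v)jH^n$. Therefore
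\begin{equation}\label{low}
\phi_j(v)\ge e^{-CA(v)j/k}.
\end{equation}
Multiplication by a section not vanishing at $x$ shows that $P_k\ge P_j$ for $j\le k$. Taking $j=\lfloor k/(1+A(v))\rfloor$ gives $\phi_k(v)\ge c'(1+A(v))^{-n}$. So $A(v)$ is uniformly bounded where $\Psi(v)\le0$, and the minimum is attained by Lemma \ref{closed} a). Let $v$ attain it. Then $\phi_k\le e^{-c}$, while \eqref{low} gives $\phi_j\ge e^{-c/2}$ for $j\le c''k$, with $0<c''<1$.

We claim that every homogeneous ideal $J$ of $R=\bigoplus R_j$ satisfies
$$\dim J_k/N_k\ge\dim J_j/N_j-C/j\qquad(1\le j\le k).$$
By Noether normalization $R$ contains a free module $R'$ over $\mathbb C[y_0,\dots,y_n]$, generated in one degree, with $\dim R_j/R'_j=O(j^{n-1})$. The submodule $J\cap R'$ has the Hilbert function of a monomial submodule. It remains to see that the proportion of monomials of degree $j$ lying in a monomial ideal does not decrease with $j$. For this, multiply $y^\alpha$ by $y_i$ with probability $(\alpha_i+1)/(j+n+1)$. This preserves the ideal, and carries the uniform distribution in degree $j$ to the one in degree $j+1$. The claim follows.

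If $J^\lambda$ is the ideal $\{v\ge rk\lambda\}$, then $\phi_j=1-\int_0^\infty(\dim J^\lambda_j/N_j)e^{-\lambda}d\lambda$. Thus $\phi_j\ge\phi_k-C/j$, and
$$\sum_{j<k}P_j\ge\phi_k\sum_{j<k}N_j+(e^{-c/2}-e^{-c})\sum_{j\le c''k}N_j-O(k^n).$$
The middle term has order $k^{n+1}$, and $\sum_{j<k}N_j/kN_k\to1/(n+1)$. Division by $kN_k\phi_k\le kN_k$ concludes the proof.
\end{proof}

\begin{lemma}\label{center}
For large $k$ the valuation $v$ of Lemma \ref{minimum} has center $x$.
\end{lemma}
\begin{proof}
Assume that its center $Z$ has dimension $d\ge1$. On a log smooth model, $v$ is monomial with positive weights $w$ along a stratum $\Sigma$ dominating $Z$. Take a general $x'\in Z$ and a general point of $\Sigma$ over it. At the latter point choose three groups of coordinates $(y,t,u)$. The $y_i$ define the components through $\Sigma$. The functions $t_1,\dots,t_d$ come from $X$ and are parameters on $Z$ at $x'$. The $u_i$ complete the system.

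Order the monomials $y^\beta t^\alpha u^\gamma$ first by $w\cdot\beta$, then by $|\alpha|$, then lexicographically. A basis $\{s_i\}$ of $R_k$ with distinct lowest monomials is adapted to $v$. Let $\alpha(s_i)$ be the exponent of $t$ in the lowest monomial, and put $q_i=e^{-v(s_i)/rk}/P_k$. The monomial valuation $v_\epsilon$ with weights $(w,\epsilon,0)$ has center $x'$. For small $\epsilon>0$ it satisfies $v_\epsilon(s_i)=v(s_i)+\epsilon|\alpha(s_i)|$ and $A(v_\epsilon)=A(v)+d\epsilon$. Hence
\begin{equation}\label{vary}
\Psi(v_\epsilon)\le\Psi(v)+\epsilon\Big(\frac d{n+1}-\frac1{rk}\sum q_i|\alpha(s_i)|\Big)+O(\epsilon^2).
\end{equation}

Fix $(\beta,\gamma)$. Let $G_j\subset\mathbb N^d$ be the set of $\alpha$ such that $y^\beta t^\alpha u^\gamma$ is the lowest monomial of an element of $R_j$. Let $B_j$ be the same set for $\beta=\gamma=0$. Then $G_j+B_i\subset G_{j+i}$. Since $H$ is very ample, $0\in B_1$ and $\{0,1\}^d\subset B_d$. The Brunn--Minkowski inequality for unions of unit cubes gives, when $G_j\ne\emptyset$,
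$$|G_{j+i+d}|^{1/d}\ge|G_j|^{1/d}+|B_i|^{1/d}.$$
Now $|B_i|$ is the rank of the restriction of $R_i$ to $Z$. By \eqref{hyp}, $Z$ projects birationally onto a hypersurface of degree at least $r^d$ in $\Pin{d+1}$. So
$$|B_i|\ge\binom{i+d+1}{d+1}-\binom{i+d+1-r^d}{d+1}\qquad(i\ge r^d).$$

Put $\rho_j=(d!|G_j|)^{1/d}$ and choose $\kappa<1$ with $\kappa(\frac1{n+1}+\eta)>\frac1{n+1}$. By the last two inequalities there is $\ell$, depending only on $d,r,\kappa$, such that $\rho_{j+\ell}\ge\rho_j+\kappa r\ell$ whenever $\rho_j>0$. As $\rho_j$ is nondecreasing, $\rho_j\le\max\{0,\rho_k-\kappa r(k-j-\ell)\}$ for $j\le k-\ell$. Comparison with an integral yields
$$\sum_{j<k}|G_j|\le|G_k|\Big(\ell+\frac{\rho_k}{(d+1)\kappa r}\Big).$$
Among subsets of $\mathbb R^d_{\ge0}$ of given volume, a simplex $\{|\alpha|\le\rho\}$ minimizes the mean of $|\alpha|$. Applying this to $G_k+[0,1]^d$ we obtain
$$\sum_{\alpha\in G_k}|\alpha|\ge|G_k|\Big(\frac{d\rho_k}{d+1}-\frac d2\Big)\ge d\kappa r\sum_{j<k}|G_j|-C|G_k|.$$
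Multiply by $e^{-w\cdot\beta/rk}$, sum over $(\beta,\gamma)$ and divide by $rkP_k$. For large $k$ the result is
$$\frac1{rk}\sum q_i|\alpha(s_i)|\ge d\kappa\,\theta(v)-\frac Ck>\frac d{n+1}.$$

By \eqref{vary}, every general $x'\in Z$ therefore lies in a set $X(\lambda,a)$ with $(\lambda,a)$ rational and
$$\log\Big(\frac1{N_k}\sum e^{-\lambda_i/rk}\Big)+\frac a{n+1}<\Psi(v).$$
These are countably many closed sets, so one of them contains $Z$, and hence $x$. This contradicts the minimality of $v$.
\end{proof}

\begin{theo}\label{above}
If $x\in Bs|K+M|$, then $L^n=1$ and $\varepsilon(L,x)=1$.
\end{theo}
\begin{proof}
Lemma \ref{kf} gives $S\ge\frac n{n+1}(L^n)^{1/n}$. If $S\le n/(n+1)$, the same lemma and \eqref{hyp} give the statement. So assume $S>n/(n+1)$ and take $v$ as above. We show that $|K+M|$ is free at $x$.

Let $s_0\in R_1$ be nonzero at $x$. Choose a basis $\{s_i\}_{i\ge1}$ of $R_k$ adapted both to $v$ and to the filtration by the subspaces $s_0^{k-j}R_j$. With $q_i=e^{-v(s_i)/rk}/P_k$ put
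$$D=\frac{n+1}{rk}\sum q_i\dv(s_i)\equiv(n+1)L.$$
Differentiating $\Psi(tv)$ at $t=1$ gives $v(D)=A(v)$. For $u\in\Val_x$, apply Lemma \ref{closed} b) to $\epsilon u$ and $v$, and let $\epsilon\to0$. Minimality gives $u(D)\le A(u)$. Thus $(X,D)$ is log canonical at $x$.

The weights $q_i$ of the $s_i$ lying in $s_0^{k-j}R_j$ add up to $P_j/P_k$. Summing over $j<k$ shows that
$$D'=D-\frac{(n+1)\theta(v)}r\dv(s_0)$$
is effective. It agrees with $D$ near $x$, and $D'\equiv tL$ with $t=(n+1)(1-\theta(v))<n$.

By Lemma \ref{center} we can choose $b$ with $b\,v(\m)>A(v)$. For small $\epsilon>0$, the point $x$ is isolated in the zero locus of $\mathcal J((1-\epsilon)D'\cdot\m^{b\epsilon})$, and $M-(1-\epsilon)D'-b\epsilon H$ is ample. Nadel's vanishing theorem gives a section of $K+M$ which is nonzero at $x$.
\end{proof}

\section{Two classes of examples of degree $n^n$}\label{examples}

These examples show that neither nonsplit extensions nor stable bundles can be left out of Theorem \ref{main}. Here $n\ge2$.

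\subsection{Extensions of line bundles}
A general hypersurface of degree $4a+2$ in the $(n+1)$-dimensional space $\mathbb P(2a+1,2,1,\dots,1)$, with $L=\cO(1)$, has $L^n=1$ and $h^0(L)=n$. Here $E=L^{\oplus n}$. For $n=2$ this is the regular family of \cite{BD}.

Let $X=C^{(n)}$ be the symmetric product of a curve of positive genus, and let $L_i$ be the divisor $p_i+C^{(n-1)}$. For distinct $p_i$ these divisors meet transversely at the single point $x=\sum p_i$, and $E=\bigoplus L_i$. For $n=2$ and $p_1+p_2$ in a $g^1_2$ this is the irregular family of \cite{BD}.

By specialization, $x=np_1$ is a base point of $|K+nL_1|$. Its bundle $E$ is not polystable. Otherwise, $\pi_1(X)$ being abelian, it would be a sum of line bundles, and $x$ would be cut out by $n$ divisors numerically equivalent to $L_1$. All such divisors have the form $p+C^{(n-1)}$, and only one of them contains $x$.

\subsection{Stable bundles}
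Let $F_0$ be a stable bundle of rank $n$ with trivial determinant on a curve of genus at least two. Take an extension $0\to F_0^*\to V\to\mathbb C_p\to0$ with $V$ locally free. All nonzero quotients of $V$ have positive degree, so the tautological bundle $L$ on $X=\mathbb P(V)$ is ample, with $L^n=1$. Let $F$ be the pullback of $F_0$. The map $F^*\to L$ vanishes only at the point given by $V\to\mathbb C_p$. So every irreducible representation of a surface group in $SU(n)$ occurs in Theorem \ref{fujita}.

\section{Polarized manifolds of degree $n^n$}\label{equal}

In this section it is assumed that $L^n=1$, $\varepsilon(L,x)=1$ and $x\in Bs|K+M|$. We write $\deg D=DL^{n-1}$. Degrees of divisors and sheaves lie in $n^{1-n}\mathbb Z$, and $\deg H=r$.

Fix a small rational $\tau>0$ and put $\delta=\tau^{2n+1}$. The divisor $\pi^*L-(1-\delta)\mathcal E$ is ample. Some multiple $m_0M$ separates jets of order $\lceil(1-\delta)nm_0\rceil$ at $x$ \cite[5.1.17]{Laz}, and $K+mM$ is spanned for some $m_0$ consecutive values of $m$. Choose a model over a finitely generated ring $\Lambda\subset\mathbb C$, smooth over $\mathbb Z$. After localizing $\Lambda$, these properties, those of $H$, and $x\in Bs|K+M|$ hold on all geometric fibers.

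Until further notice $X$ is a geometric fiber over a closed point, with ground field $\kk$ of characteristic $p$. It lifts to $W_2(\kk)$. The constants in $O(\cdot)$ are independent of $\tau$ and of the fiber. Finitely many of them occur; $\tau$ is small with respect to all of them, and $p$ is large with respect to $\tau$. Intersecting on the blow up gives, for every effective divisor $D$,
\begin{equation}\label{mult}
\mult_xD\le(1-\delta)^{1-n}\deg D\le2\deg D.
\end{equation}

Fix a member $H$ of $|H|$ missing $x$, and regard the $R_j$ as subspaces of $\kk(X)$. For parameters $z_1,\dots,z_n$ at $x$ put
$$\mathfrak a=(z_1^p,\dots,z_n^p)\subset\cO_x,\qquad I_j=R_j\cap\mathfrak a,\qquad a=\lceil(1+\tau^2)p/r\rceil.$$
The ideal $\mathfrak a$ does not depend on the parameters and is stable under derivations. Order monomials by degree and then lexicographically. The exponent of the lowest monomial gives a valuation $\nu:\kk(X)^*\to\mathbb Z^n$. Standard basis vectors are denoted by $e_i$.

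\begin{lemma}\label{count}\mbox{}
\begin{itemize}
\item[a)] If $p\le rj\le2p$, then $\dim I_j\le n(rj-p)^n/n!+O(\delta p^n)$.
\item[b)] For any choice of parameters there are $f_1,\dots,f_n\in I_a$ with $\nu(f_i)=pe_i+\gamma_i$, where $\gamma_i\in\mathbb N^n$ and $|\gamma_i|=O(\tau^2p)$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{mult}, the values of $\nu$ on $I_j$ lie in the $n$ simplices
$$\{pe_i+\gamma:\gamma\in\mathbb N^n,\ |\gamma|\le rj-p+O(\delta p)\}.$$
This proves a).

The Cartier operator sends a section of $K+pM$ to a section of $K+M$, and the latter vanishes at $x$. This means that in every section of $K+pM$ the coefficient of $(z_1\cdots z_n)^{p-1}$ is zero, with respect to $dz_1\wedge\dots\wedge dz_n$ and the $p$-th power of a frame of $M$. Taking this coefficient of a product is a perfect pairing on $\cO_x/\mathfrak a$. So the images of $R_a$ and of $H^0(K+pM-aH)$ in $\cO_x/\mathfrak a$ are orthogonal.

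Products of sections show that $K+pM-aH$ separates jets of order $np-ra-O(\delta p)$. Using the symmetry $\alpha_i\mapsto p-1-\alpha_i$, we get
\begin{align*}
\dim R_a/I_a&\le\#\{\alpha\in\{0,\dots,p-1\}^n:|\alpha|\le ra+O(\delta p)\}\\
&=\big((ra)^n-n(ra-p)^n\big)/n!+O(\delta p^n).
\end{align*}
Hence $\dim I_a\ge(n-O(\tau))(\tau^2p)^n/n!$. Each simplex has at most $(1+O(\tau))(\tau^2p)^n/n!$ points, so all $n$ of them are met.
\end{proof}

Fix such $f_i$ and define
$$s:\kk(X)^n\to\kk(X),\qquad s(g_1,\dots,g_n)=\sum g_if_i.$$
The {\it height} $\hgt(g)$ of a rational function is the degree of its polar divisor, with $\hgt(0)=0$. By \eqref{mult}, $|\nu(g)|\le4\hgt(g)$ for $g\ne0$. A function, vector or matrix is called {\it short} if its entries have height $O(\tau p)$. Sums, products and quotients of a bounded number of short functions are short. If $g$ is short and $\partial\in H^0(T_X(H))$, then $\partial g$ is short, because $\hgt(\partial g)\le2\hgt(g)+r$.

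\begin{lemma}\label{short}\mbox{}
\begin{itemize}
\item[a)] If $s(g)=0$ and all $\hgt(g_i)\le p/8$, then $g=0$.
\item[b)] If $s(g)=0$ and $g\in\cO_x^n$, then $\ord_xg_i\ge p/2$ for all $i$.
\item[c)] If $rj\le p+O(\tau p)$, every $f\in I_j$ equals $s(\Phi f)$ for a unique short vector $\Phi f$.
\end{itemize}
\end{lemma}
\begin{proof}
a) If $g_i\ne0$, then $|\nu(g_if_i)-pe_i|<p$. These values are distinct, so the terms cannot cancel.

b) If $g\ne0$, the least of the $\nu(g_if_i)$ is attained for two indices. It then has two coordinates which are at least $p$. So every $g_if_i$ has order at least $2p$, while $\ord_xf_i=p+O(\tau^2p)$.

c) We may assume $ra\le rj\le(1+C\tau)p$. Choose $C'$ with $(n+1)C'^n\ge n(C+C')^n+1$, and put $b=\lceil C'\tau p/r\rceil$. Lemma \ref{count} a) gives $(n+1)N_b>\dim I_{j+b}$. So there is a nontrivial relation $g_0f=\sum g_if_i$ with coefficients in $R_b$. By a), $g_0\ne0$, and we take $\Phi f=(g_i/g_0)$. Uniqueness also follows from a).
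\end{proof}

By uniqueness $\Phi$ is linear, $\Phi f_i=e_i$, and $\Phi(yf)=y\Phi f$ for $y\in R_1$. For $a\le j\le(1+\tau)p/r$, let $\cG_j\subset\kk(X)^n$ be the reflexive hull of the sheaf $\Phi(I_j)\cdot\cO(-jH)$. Then
$$\cO(-aH)^n\subset\cG_a\subset\cG_{a+1}\subset\cdots,\qquad s(\cG_j)\subset\cO_X.$$

\begin{lemma}\label{chern}
Let $D=c_1(\cG_j(jH))$. Then
\begin{itemize}
\item[a)] $D^2L^{n-2}\ge0$ and $\Delta(\cG_j)L^{n-2}\le(n+1)D^2L^{n-2}$;
\item[b)] $\deg\cG_j=-np+O(\tau^2p)$.
\end{itemize}
\end{lemma}
\begin{proof}
Outside codimension two, $\cG_j(jH)$ is locally free and generated by $\Phi(I_j)$. The usual dimension count shows that $n+1$ general elements $\Phi h_0,\dots,\Phi h_n$ still generate it outside codimension two. This gives an exact sequence
$$0\to\cO(-D)\to\cO^{n+1}\to\cG_j(jH)\to\mathcal T\to0,$$
with $\mathcal T$ supported in codimension at least two and $|D|$ without fixed components. Thus $D^2L^{n-2}\ge0$. Moreover $\Delta(\cG_j)=(n+1)D^2-2n\,\mathrm{ch}_2(\mathcal T)$, and $\mathrm{ch}_2(\mathcal T)$ is effective. This proves a).

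In b) the lower bound is $\deg\cG_j\ge-nra$. For the upper bound put $t=rj-p\le\tau p$ and $b=\lfloor p/16r\rfloor$. Consider the map $R_b^{n+1}\to I_{j+b}$ given by $g\mapsto\sum g_ih_i$. The entries of $\sum g_i\Phi h_i$ have height at most $p/8$. So by Lemma \ref{short} a) the kernel is $H^0(bH-D)$. Lemma \ref{count} a) now gives
\begin{align*}
n!\,h^0(bH-D)&\ge(n+1)(rb)^n-n(rb+t)^n-O(\delta p^n)\\
&=(rb-nt)^n-O(\tau^2p^n).
\end{align*}
On the other hand, let $B$ be a line bundle with $\beta=\lfloor\deg B/r\rfloor\ge0$. On a curve section it has at most $r^n(\beta+1)$ sections. Induction on hyperplane sections gives $h^0(B)\le r^n\binom{\beta+n}n$. Hence
$$n!\,h^0(bH-D)\le(rb-\deg D+nr)^n.$$
It follows that $\deg D\le nt+O(\tau^2p)$. Since $\deg\cG_j=\deg D-nrj$, this proves b).
\end{proof}

There are about $\tau p/r$ indices $j$, but only $O(\tau^2p)$ possible degrees. Nested reflexive sheaves of the same rank and degree coincide. So we can fix $j$ with
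$$\cG:=\cG_j=\cG_{j+2}.$$
Let $D_0$ be the divisor of the determinant of $\cO(-aH)^n\to\cG$. Then
\begin{equation}\label{sandwich}
\deg D_0=O(\tau^2p),\qquad\cG(-D_0)\subset\cO(-aH)^n\subset\cG.
\end{equation}

\begin{lemma}\label{connection}
$\cG$ has an integrable connection $\nabla$ for which $s:\cG\to\cO_X$ is horizontal. For $\partial\in H^0(T_X(H))$, the operator $\nabla_\partial$ sends short vectors to short vectors.
\end{lemma}
\begin{proof}
For $f\in I_j$ and $y\in R_1$, the form $y\,df-jf\,dy$ is a section of $\Omega^1((j+1)H)$. Hence, for $\partial\in H^0(T_X(H))$,
$$f':=y\,\partial f-jf\,\partial y\in I_{j+2}.$$
Taking $y=1$ gives $\partial f\in I_{j+2}$.

Choose a basis $\partial_1,\dots,\partial_n$ of the derivations of $\kk(X)$ inside $H^0(T_X(H))$. Define a connection on $\kk(X)^n$ by $\nabla_{\partial_l}e_i=\Phi(\partial_lf_i)$. Then $s$ is horizontal. By Cramer's rule, every $\partial\in H^0(T_X(H))$ and every bracket $[\partial_l,\partial_m]$ has coordinates of bounded height in this basis. So covariant derivatives along them preserve shortness. The curvature, evaluated on $\partial_l,\partial_m,e_i$, is then a short vector killed by $s$. It vanishes by Lemma \ref{short} a).

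In the same way $y\nabla_\partial\Phi f-j(\partial y)\Phi f$ is short and is mapped to $f'$, so it equals $\Phi f'$. Therefore
$$\nabla_{\partial/y}(y^{-j}\Phi f)=y^{-j-2}\Phi f'.$$
On the open set where $y$ generates $\cO(H)$, the fields $\partial/y$ generate $T_X$, and the vectors $y^{-j}\Phi f$ generate $\cG_j$ outside codimension two. Hence $\nabla\cG_j\subset\cG_{j+2}\otimes\Omega^1=\cG_j\otimes\Omega^1$.
\end{proof}

The $p$-curvature involves $p$ derivatives and need not be short, so a different argument is required for it. The one below is in the spirit of the rigidity argument of Esnault and Groechenig \cite{EG}.

\begin{prop}\label{pcurv}
The $p$-curvature $\psi$ of $\nabla$ is zero.
\end{prop}
\begin{proof}
Since $s$ is horizontal, $s\psi=0$. Apply Lemma \ref{cartier} b), with the lifting $z_i\mapsto z_i^p$ on an open set $U_0\ni x$. The endomorphisms $c_{\alpha\beta}=h_{\alpha\beta}(\psi)$ form a cocycle, and
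\begin{equation}\label{cocycle}
sc_{\alpha\beta}=0,\qquad\nabla c_{\alpha\beta}=\zeta_\beta(\psi)-\zeta_\alpha(\psi).
\end{equation}

By \eqref{sandwich}, local endomorphisms of $\cG$ are matrices with entries in $\cO(D_0)$. Projecting $D_0$ to $\Pin n$ gives a divisor $D_1=bH+\dv(g)\ge D_0$, with $g\in R_b$ and $1\le b=O(\tau^2p)$. Since $H^1(\cO(D_1))=0$, we can write $c_{\alpha\beta}=u_\beta-u_\alpha$, where $u_\alpha$ has entries in $\cO(D_1)$ on $U_\alpha$.

The function $g\,s(u_\alpha e_i)$ does not depend on $\alpha$, and it lies in $I_{a+b}$. By Lemma \ref{short} c) there is a short matrix $w$ with $sw=su_\alpha$. Replace $u_\alpha$ by $u_\alpha-w$. Now $su_\alpha=0$, and the poles of $u_\alpha$ on $U_\alpha$ are bounded by a divisor $D_2$ of degree $O(\tau p)$, the same for all $\alpha$.

By \eqref{cocycle}, the matrix of rational forms $\vartheta=\zeta_\alpha(\psi)-\nabla u_\alpha$ does not depend on $\alpha$. Computing on each $U_\alpha$, the poles of $\vartheta(\partial_l)$ are bounded by $D_0+H+2D_2$ plus those of the vectors $\nabla_{\partial_l}e_i$. So $\vartheta(\partial_l)$ is short. Since $s\vartheta=0$, Lemma \ref{short} a) gives $\vartheta=0$. On $U_0$ this reads
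$$[\nabla_{\partial/\partial z_i},u_0]=z_i^{p-1}\psi_i.$$
Take the commutator with $\nabla_{\partial/\partial z_i}$ another $p-1$ times. As $\psi_i$ is horizontal, we get
\begin{equation}\label{comm}
[\psi_i,u_0]=(p-1)!\,\psi_i=-\psi_i.
\end{equation}

Multiply the columns of $u_0$ by a local equation of $D_2$ and apply Lemma \ref{short} b). By \eqref{mult}, all entries of $u_0$ have order at least $p/2-O(\tau p)>0$ at $x$. If $\psi_i\ne0$, the least order of an entry would be larger on the left side of \eqref{comm} than on the right. Hence $\psi_i=0$.
\end{proof}

In the next statement $X$ is again the complex manifold.

\begin{theo}\label{sheaf}
There is a slope semistable reflexive sheaf $\cF$ of rank $n$ on $X$, with $c_1(\cF)\equiv-M$ and $\Delta(\cF)L^{n-2}\le0$, and a map $\cF\to\cO_X$ whose image equals $\m$ near $x$.
\end{theo}
\begin{proof}
We first work on the fiber of characteristic $p$. By Proposition \ref{pcurv} and Lemma \ref{cartier} a), $s:\cG\to\cO_X$ is the Frobenius pullback of a map $\cF\to\cO_X$. The sheaf $\cF$ is reflexive, because Frobenius is faithfully flat.

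Let $J\subset\cO_x$ be the stalk of the image, so that $s(\cG)_x=J^{[p]}$. By \eqref{sandwich}, a local equation of $D_0$ multiplies $J^{[p]}$ into $\mathfrak a$. It has order less than $p$ by \eqref{mult}, so $J\subset\m$. If $J\ne\m$, then $J\subset(z_1,\dots,z_{n-1},z_n^2)$ for suitable parameters. Then
$$I_a\subset J^{[p]}\subset(z_1^p,\dots,z_{n-1}^p,z_n^{2p}),$$
against Lemma \ref{count} b). Hence $J=\m$.

The intersection numbers below lie in $n^{1-n}\mathbb Z$, so errors of size $O(\tau^2)$ can be dropped. Lemma \ref{chern} b) gives $\deg\cF=-n$. If $Q$ is a torsion free quotient of $\cF$ of rank $e$, then $\cO(-aH)^n\to\Fr^*Q$ is generically onto. So $p\deg Q\ge-era$, and $\deg Q\ge-e$. Thus $\cF$ is semistable.

Put $B=c_1(\cF)+M$ and $t=rj-p\le\tau p$. Then $\deg B=0$, and the divisor of Lemma \ref{chern} is $D\equiv pB+ntL$. That lemma gives
$$0\le D^2L^{n-2}=p^2B^2L^{n-2}+n^2t^2.$$
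So $B^2L^{n-2}\ge0$, and $B\equiv0$ by the Hodge Index Theorem. The same lemma then gives $p^2\Delta(\cF)L^{n-2}\le(n+1)n^2t^2$, so $\Delta(\cF)L^{n-2}\le0$.

The statement thus holds over a dense set of closed points of $\operatorname{Spec}\Lambda$. By Riemann--Roch and Lemma \ref{langer} the sheaves obtained form a bounded family. Together with their maps to $\cO_X$, they occur in a flat family over a $\Lambda$-scheme of finite type. The properties in the statement define a constructible subset of this scheme. Its image in $\operatorname{Spec}\Lambda$ is dense, hence contains the generic point. So the subset has a complex point over the given embedding $\Lambda\subset\mathbb C$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{fujita}}

\begin{proof}[Proof of Theorem \ref{main}]
For $n=1$ both conditions say that $M=\cO(x)$. Let $n\ge2$. Proposition \ref{koszul} shows that ii) implies i), and gives uniqueness.

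Assume i). By Theorem \ref{above}, $M^n=n^n$ and Theorem \ref{sheaf} applies. Bogomolov's inequality gives $\Delta(\cF)L^{n-2}=0$. By Lemma \ref{nak}, $E=\cF^*$ is a numerically projectively flat bundle with $c_1(E)\equiv M$. It is therefore ample, with $c_n(E)=L^n=1$.

The map $\cF\to\cO_X$ is a section $s$ of $E$ having $x$ as an isolated reduced zero. This point contributes $1$ to $c_n(E)$. Since $E$ is ample, any other connected component of the zero scheme would contribute a positive number, by the Fulton--Lazarsfeld positivity of cone classes \cite[Theorem 12.1]{Ful}. So $x$ is the whole zero scheme. Finally $\det E=M$ by Proposition \ref{koszul} a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{fujita}]
Put $M=\sum L_i$. For $Z$ of dimension $d$, the number $M^dZ$ is a sum of $n^d$ positive integers. So Theorem \ref{main} applies at every point. If there is a base point then $M^n=n^n$, so all products $L_{i_1}\cdots L_{i_n}$ equal $1$. The Hodge Index Theorem gives $L_i\equiv L$. In this case the bundles $E$ of Theorem \ref{main} are the bundles $F\otimes L$ of the statement. A finite zero scheme of a section has length $c_n(F\otimes L)=1$, so it is a reduced point. This proves the first part.

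Assume that $\pi_1(X)$ has no nontrivial representation in $U(n)$. Then numerically trivial line bundles are trivial and $H^1(\cO_X)=0$. By Lemma \ref{nak} c), $F$ is a successive extension of unitary flat bundles, hence trivial. So a base point forces $L_i=L$, and it is the complete intersection of $n$ members of $|L|$. In particular $h^0(L)\ge n$.

For $L^n=1$, Fujita's inequality \cite[(4.2)]{Fu} reads $\dim Bs|L|<n+1-h^0(L)$, with $\dim\emptyset=-1$. If $h^0(L)>n$, then $|L|$ defines a finite morphism of degree one onto $\Pin n$. This is case i), where $K+nL=\cO(-1)$ is indeed not spanned. If $h^0(L)=n$, then a basis of $H^0(L)$ has a finite zero scheme, which is one reduced point. By the first part this point is the base locus of $|K+nL|$. This is case ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} G. M. Besana and S. Di Rocco, {\it On polarized surfaces of low degree whose adjoint bundles are not spanned}, arXiv:math/0009122.
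\bibitem{Cat} F. Catanese, {\it Pluricanonical maps and the Fujita conjecture}, arXiv:2206.05142.
\bibitem{CKMS} J. Chen, A. K\"uronya, Y. Mustopa and J. Stix, {\it Convex Fujita numbers are not determined by the fundamental group}, arXiv:2301.06367.
\bibitem{DI} P. Deligne and L. Illusie, {\it Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).
\bibitem{DK} J.-P. Demailly and J. Koll\'ar, {\it Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
\bibitem{EL} L. Ein and R. Lazarsfeld, {\it Global generation of pluricanonical and adjoint linear series on smooth projective threefolds}, J. Amer. Math. Soc. 6 (1993).
\bibitem{EG} H. Esnault and M. Groechenig, {\it Rigid connections and $F$-isocrystals}, Acta Math. 225 (2020).
\bibitem{KF} K. Fujita, {\it Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. 140 (2018).
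\bibitem{Fu87} T. Fujita, {\it On polarized manifolds whose adjoint bundles are not semipositive}, Adv. Stud. Pure Math. 10 (1987).
\bibitem{Fu} T. Fujita, {\it Classification Theories of Polarized Varieties}, Cambridge Univ. Press, 1990.
\bibitem{Ful} W. Fulton, {\it Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem{GH} P. Griffiths and J. Harris, {\it Residues and zero-cycles on algebraic varieties}, Ann. of Math. 108 (1978).
\bibitem{Han} J. Han, {\it A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.
\bibitem{Hel} S. Helmke, {\it On Fujita's conjecture}, Duke Math. J. 88 (1997).
\bibitem{JM} M. Jonsson and M. Musta\c t\u a, {\it Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem{JoM} S.-Y. Jow and E. Miller, {\it Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).
\bibitem{Katz} N. Katz, {\it Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).
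\bibitem{Kaw} Y. Kawamata, {\it On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. 308 (1997).
\bibitem{Lan} A. Langer, {\it Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004); Addendum, ibid. 160 (2004).
\bibitem{Laz} R. Lazarsfeld, {\it Positivity in Algebraic Geometry I, II}, Springer, 2004.
\bibitem{Nak} N. Nakayama, {\it Zariski-decomposition and Abundance}, MSJ Memoirs 14, 2004.
\bibitem{OAI} OpenAI, {\it Fujita's freeness conjecture}, preprint, September 23, 2026, github.com/openai/math.
\bibitem{Re} I. Reider, {\it Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. 127 (1988).
\bibitem{Tak} S. Takagi, {\it Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006).
\bibitem{Tan} S.-L. Tan, {\it Cayley--Bacharach property of an algebraic variety and Fujita's conjecture}, J. Algebraic Geom. 9 (2000).
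\bibitem{XZ} C. Xu and Z. Zhuang, {\it Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\bibitem{YZ} F. Ye and Z. Zhu, {\it On Fujita's freeness conjecture in dimension 5}, Adv. Math. 371 (2020).
\end{thebibliography}

\end{document}
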